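\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Pd}{\check{\mathbb P}^n}
\newcommand{\Xr}{X_{\mathrm{reg}}}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Algebraic section volume functions of convex bodies and root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R^n$ be a convex body with $C^\infty$ boundary whose section function $A_K(\xi,t)$ is algebraic in $t$ for a set of directions $\xi$ of positive measure. Nothing is assumed about the form of the equation or its dependence on $\xi$. We prove that for even $n$ the branches of $A_K$ form an irreducible root system of type $A$, $D$ or $E$, and that type $A_1$ corresponds exactly to ellipsoids. Every type occurs in every even dimension $n\ge4$, so the possible degrees of $A_K$ are precisely $r(r+1)$ for $r\ge1$, $2r(r-1)$ for $r\ge4$, and $72$, $126$, $240$. As an application, equations with at most three terms characterize ellipsoids in all dimensions, while equations with four terms fail to do so in every even dimension. This extends Agranovsky's theorem on two-term equations and Shan's theorem for odd $n$.
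\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation of the problem}
Let $K\subset\R^n$, $n\ge2$, be a convex body. Its \emph{section function}
$$A_K(\xi,t)=\mathrm{Vol}_{n-1}\big(K\cap\{x\cdot\xi=t\}\big),\qquad \xi\in S^{n-1},$$
is positive between $a(\xi)=\min_K x\cdot\xi$ and $b(\xi)=\max_K x\cdot\xi$. Algebraic equations for $A_K$ are always understood on the interval $a(\xi)<t<b(\xi)$.

For an ellipsoid, $A_K=c(\xi)\big((t-a)(b-t)\big)^{(n-1)/2}$. Several converse statements are known when $\partial K$ is $C^\infty$. The body is an ellipsoid if $A_K$ is a polynomial in $t$ \cite{A1,KMY}, or a polynomial times the square root of a quadratic polynomial \cite{AKRY}. Agranovsky \cite{A2} conjectured that it is enough for some power of $A_K$ to be a polynomial in $t$. In \cite{A3} he proved that a strictly convex $K$ is an ellipsoid if
\begin{equation}\label{E:two}
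q(\xi)A_K^m(\xi,t)+p(\xi,t)=0,
\end{equation}
where $p,q$ are nonzero polynomials in all their variables. Recently Shan \cite[Theorem 1.4]{Sh} showed that for odd $n$ and semialgebraic $\partial K$, equation \eqref{E:two} can be replaced by any nontrivial polynomial relation between $\xi$, $t$ and $A_K$.

We consider arbitrary algebraic equations in all dimensions. It turns out that Shan's conclusion fails for every even $n$, and our aim is to list all the algebraic types of section functions which then occur.

Call $A_K(\xi,\cdot)$ \emph{algebraic} if $P(t,A_K(\xi,t))=0$ for some nonzero polynomial $P$, which may depend on $\xi$ in any way. If $\partial K$ is $C^\infty$, such a function is smooth and semialgebraic, hence real analytic \cite[Proposition 8.1.8]{BCR}. Its \emph{branches} are the roots of its minimal polynomial over $\C(t)$, viewed as germs at a regular point. Their number is its \emph{degree}, and its Galois group over $\C(t)$ is the monodromy group permuting them.

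\subsection{Main result}
For a root system $\Phi$, we denote by $W(\Phi)$ its Weyl group and by $\Aut\Phi$ its group of linear automorphisms.

\begin{theorem}\label{T:main}
Let $K\subset\R^n$ be a convex body with $C^\infty$ boundary. Suppose that $A_K(\xi,\cdot)$ is algebraic for all $\xi$ in a subset of $S^{n-1}$ of positive measure. Then $A_K$ is an algebraic function of $(\xi,t)$. If $n$ is odd, $K$ is an ellipsoid. If $n$ is even, there is an irreducible root system $\Phi$ of one of the types
\begin{equation}\label{E:list}
A_r\ (r\ge1),\qquad D_r\ (r\ge4),\qquad E_6,\quad E_7,\quad E_8
\end{equation}
with the following properties.
\begin{enumerate}
\item For all $\xi$ outside a proper algebraic subset of $S^{n-1}$, the branches of $A_K(\xi,\cdot)$ form, in their real linear span, a root system isomorphic to $\Phi$. The Galois group $G$ satisfies $W(\Phi)\subset G\subset\Aut\Phi$.
\item $K$ is an ellipsoid if and only if $\Phi$ has type $A_1$.
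\end{enumerate}
\end{theorem}

We call the type of $\Phi$ the \emph{type of $K$}. The list \eqref{E:list} cannot be shortened.

\begin{theorem}\label{T:examples}
Let $n\ge4$ be even, and let $f$ be a polynomial from the table
$$\begin{array}{c|c|c|c|c}
A_r,\ r\ge2 & D_r & E_6&E_7&E_8\\ \hline
x_1^{r+1}&x_1^2x_2+x_2^{r-1}&x_1^3+x_2^4&x_1^3+x_1x_2^3&x_1^3+x_2^5
\end{array}$$
For small $\varepsilon>0$, the component of $\{|x|^2+f(x)\le\varepsilon\}$ containing the origin is a convex body with analytic boundary of positive curvature. Its section function is algebraic, has the indicated type, and has Galois group $W(\Phi)$. For $n=2$ the types which occur are exactly the $A_r$.
\end{theorem}

\begin{corollary}\label{C:degree}
Let $n\ge4$ be even. The degrees, in a generic direction, of algebraic section functions of $C^\infty$ convex bodies in $\R^n$ are exactly the numbers
$$r(r+1)\quad(r\ge1),\qquad 2r(r-1)\quad(r\ge4),\qquad 72,\quad126,\quad240.$$
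Such a function is expressible by radicals over $\C(t)$ if and only if its degree is $2$, $6$, $12$ or $24$.
\end{corollary}

The theorem of \cite{A3} takes the following sharp form.

\begin{corollary}\label{C:three}
Let $K\subset\R^n$ be a convex body with $C^\infty$ boundary. Suppose that for each $\xi$ in a set of positive measure there are distinct integers $m_1,m_2,m_3\ge0$ and polynomials $p_1,p_2,p_3$, not all zero, such that
$$p_1(t)A_K^{m_1}(\xi,t)+p_2(t)A_K^{m_2}(\xi,t)+p_3(t)A_K^{m_3}(\xi,t)=0.$$
Then $K$ is an ellipsoid. With four terms this is false in every even dimension, even if the coefficients are polynomials in $(\xi,t)$.
\end{corollary}

\begin{remark}
The examples of type $A_r$ can be seen by hand. For $\xi'=(\xi_2,\dots,\xi_n)\ne0$, slicing by the hyperplanes $x_1=s$ gives
$$A_K(\xi,t)=\frac{c_n}{|\xi'|}\int_{s_1}^{s_2}\Big(\varepsilon-s^2-s^{r+1}-\frac{(t-\xi_1s)^2}{|\xi'|^2}\Big)^{\frac{n-2}2}ds,$$
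where $s_1,s_2$ are two of the $r+1$ zeros of the bracket. For even $n$ the integrand has a polynomial primitive $\Pi$, and the branches are proportional to the differences $\Pi(s_i)-\Pi(s_j)$.
\end{remark}

\subsection{Motivation and comments}
The subject originates in Arnold's problems \cite[1987-14, 1990-27]{Ar} on bodies for which the volume cut off by a hyperplane is algebraic; see the survey \cite{ABKVY}. Vassiliev \cite{V1} proved that there are no such smooth bodies in even dimensions, and Shan \cite{Sh} proved that in odd dimensions the smooth convex ones are ellipsoids. The section function is the derivative of the cutoff volume, so its algebraicity is a weaker condition. For odd $n$, Theorem \ref{T:main} only relaxes the hypotheses of Shan's theorem. Its main content is the even-dimensional case.

Several ingredients are borrowed. The continuation of volumes as periods, the reflection group acting on their germs, and the obstruction in odd dimensions come from the work of Vassiliev \cite{V1,V2}. The link between finite Picard--Lefschetz monodromy and the types $A$, $D$, $E$ is classical; see \cite{AGV} and \cite[\S4.4]{D2}. Moment conditions were used to characterize ellipsoids in \cite{A1,A3}, and linear relations between moments in \cite{Bo}. The proof of Lemma \ref{L:gen} is modelled on the topological Radon transform \cite{Br}, and the arcs in Section \ref{S:parity} are a variant of the matching paths of Donaldson and Seidel \cite{Se}. The principal new step is the irreducibility of $\Phi$, proved with no assumption on the complex singularities of $\partial K$.

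\section{The outline of the proof}

The moments of $A_K$ are polynomials in $\xi$. We use this to show that $\partial K$ lies on an irreducible algebraic hypersurface $X$. Then $A_K$ is the period of a vanishing cycle in the hyperplane sections of $X$. If it has finitely many branches and $n$ is even, the Picard--Lefschetz formula makes them a root system $\Phi$.

The singularities of $X$ might give rise to monodromy which permutes several irreducible components of $\Phi$. We exclude this in two steps. First, singular strata of codimension one in $X$ contribute only elements of the Weyl group. Second, the remaining strata have dual hypersurfaces with very degenerate second fundamental form. By Morse theory, such hypersurfaces cannot obstruct the extension of a single-valued choice of component from the real hyperplanes through an interior point of $K$. The function $A_K$ provides such a choice.

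To recognize ellipsoids we continue the Cauchy transform of $A_K$. If all intersection numbers of vanishing cycles are even, its monodromy modulo $2$ distinguishes the two supporting hyperplanes among all complex tangent hyperplanes of a given direction. This forces the dual variety of $X$ to be a quadric.

\section{Preparations}

\subsection{Algebraization and complexification}
We place the origin in the interior of $K$ and write $A=A_K$. Extend $A$ to all real $\xi\ne0$ as a positively homogeneous function of $(\xi,t)$ of degree $-1$. Then $A(-\xi,-t)=A(\xi,t)$, and the moments
\begin{equation}\label{E:moments}
\mu_k(\xi)=\int_{\R}A(\xi,t)t^k\,dt=\int_K(x\cdot\xi)^k\,dx
\end{equation}
are homogeneous polynomials of degree $k$. For complex vectors, the dot denotes the bilinear product.

\begin{lemma}\label{L:alg}
Under the hypotheses of Theorem \ref{T:main}, $K$ is semialgebraic.
\end{lemma}

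\begin{proof}
An algebraic function of $t$ satisfies a nontrivial linear differential equation with polynomial coefficients. Extend $A(\xi,\cdot)$ by zero. The corresponding operator sends it to a distribution supported at $a(\xi)$ and $b(\xi)$, which is killed by a power of $(t-a)(t-b)$. Hence there is $N$ such that, for a set of $\xi$ of positive measure,
\begin{equation}\label{E:ode}
\sum_{i,j=0}^Nc_{ij}t^i\partial_t^jA(\xi,\cdot)=0\quad\text{on }\R
\end{equation}
has a nonzero solution $(c_{ij})$.

A compactly supported distribution is zero if all its moments are zero. So \eqref{E:ode} is a linear system for the $c_{ij}$, whose entry in row $k\ge0$ and column $(i,j)$ is a constant multiple of $\mu_{k+i-j}(\xi)$, or zero if $k+i<j$. Its maximal minors are homogeneous polynomials. They vanish on a set of positive measure, hence identically. Solving over $\R(\xi)$ and clearing denominators, we get polynomials $c_{ij}(\xi)$, not all zero, for which \eqref{E:ode} holds for every $\xi\ne0$.

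Let $p(\xi,t)\not\equiv0$ be the coefficient of the highest derivative. If $p(\xi,b(\xi))\ne0$, then $A(\xi,\cdot)$ is analytic near $b(\xi)$. This is impossible, since it is zero on one side and positive on the other. Thus $p(\xi,b(\xi))\equiv0$.

Replace $p$ by its square-free part. On each component of the set where its leading coefficient and discriminant in $t$ are nonzero, the continuous function $b$ is one of the ordered real roots. Taking closures, we see that its graph is semialgebraic. Hence so is $K=\{x: x\cdot\xi\le b(\xi)\text{ for all }\xi\}$.
\end{proof}

From here to the end of Section \ref{S:parity}, $K$ is any semialgebraic convex body with $C^\infty$ boundary. Then $\partial K$ is a connected real analytic manifold, and its Zariski closure $X\subset\C^n$ is an irreducible hypersurface; see \cite[Propositions 8.1.8, 8.4.1]{BCR} and \cite[Lemma 2.2]{Sh}. We denote by $\Xr$ the smooth locus of $X$. It meets $\partial K$ in a dense subset. Hyperplanes through interior points of $K$ are transversal to $\partial K$, so $A$ is real analytic on the connected set
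$$\Omega=\{(\xi,t):\xi\in\R^n\setminus0,\ a(\xi)<t<b(\xi)\}.$$

\subsection{Generic hyperplanes}
Let $\overline X\subset\PP^n$ be the projective closure of $X$, let $\nu:\widetilde X\to\overline X$ be its normalization, and let $V$ be the smooth locus of $\widetilde X$. Fix an algebraic Whitney stratification of $\widetilde X$ with irreducible strata, such that $\Xr$ is the open stratum, $V$ is a union of strata, and $\nu$ is an immersion on each stratum.

The hyperplanes $H=\{x\cdot\xi=t\}$ are the points $(\xi:t)$ of the dual space $\Pd$. For a stratum $S$, let $S^*\subset\Pd$ be the dual variety of $\overline{\nu(S)}$. For the open stratum we write $X^*$. It is a hypersurface, because $\partial K$ has an open set of points of positive curvature. Put
$$D=\bigcup_SS^*,\qquad R=\Pd\setminus D.$$
Hyperplanes in $R$ are transversal to all strata. By Thom's first isotopy lemma, the stratified pairs $(\widetilde X,\nu^{-1}H)$ form a locally trivial family over $R$.

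We shall use the biduality theorem \cite[Chapter 1]{GKZ}: an irreducible variety $Z$ is the dual of $Z^*$, and if $Z^*$ is a hypersurface, the conormal variety of $Z$ projects birationally onto $Z^*$. Thus there is a dense Zariski open set $X_0^*\subset X^*$ of hyperplanes which lie on no other $S^*$ and have a single preimage in the conormal variety, this preimage being a nondegenerate tangency at a point of $\Xr$.

Let $\Sigma$ and $Y$ be the cones in $\C^n\times\C$ over $D$ and $X^*$. Choose a nonempty Zariski open cone $B\subset\{\xi\in\C^n:\xi_n\ne0\}$ over which $\Sigma$ is a finite unramified covering and all points of $Y$ represent hyperplanes in $X_0^*$. This is possible because the cone over $X^*\setminus X_0^*$ has dimension less than $n$. The part $Y_B$ of $Y$ over $B$ is connected, since $Y$ is irreducible. Put
$$U=(B\times\C)\setminus\Sigma,$$
and denote by $U_\xi,\Sigma_\xi,Y_\xi\subset\C$ the fibers over $\xi\in B$. The projection $U\to B$ is a locally trivial bundle, so the image of $\pi_1(U_\xi)$ is normal in $\pi_1(U)$. The map $\pi_1(U)\to\pi_1(R)$ is onto.

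\section{Vanishing cycles and their periods}

Homology is taken with integer coefficients, and absolute homology is reduced. For $H\in R$ put $F_H=\Xr\cap H$. The groups $H_{n-2}(F_H)$ form a local system on $R$.

Near a point of $X_0^*$, the family of sections is trivial outside a small ball about the point of tangency, and inside the ball it is a Morse degeneration. It has a \emph{local vanishing cycle} $\delta$, defined up to sign, which bounds a Lefschetz thimble in $\Xr$. The monodromy around $X_0^*$ is given by the Picard--Lefschetz formula \cite{AGV,V2}
\begin{equation}\label{E:PL}
T_\delta\gamma=\gamma-\langle\gamma,\delta\rangle\delta.
\end{equation}
Here $\langle\ ,\ \rangle$ is the intersection form, with a sign depending on $n$. It is skew-symmetric for odd $n$. For even $n$ it is symmetric and $\langle\delta,\delta\rangle=2$.

Let $\Delta\subset H_{n-2}(F_H)$ be the set of \emph{vanishing cycles}, that is, of classes obtained from the local ones by transport in $R$. Let $M$ be the group they generate. Since $X_0^*$ is connected, the monodromy is transitive on $\Delta$ up to sign. For even $n$ it is transitive, because $T_\delta\delta=-\delta$.

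A class $\gamma\in H_{n-2}(F_H)$ over a point of $U$ defines a holomorphic germ at that point, its \emph{period}
$$I_\gamma(\xi,t)=\frac1{\xi_n}\int_\gamma x_1\,dx_2\wedge\dots\wedge dx_{n-1}.$$
Periods are homogeneous of degree $-1$, and transport of cycles corresponds to their analytic continuation. Put
$$\Phi=\{I_\delta:\delta\in\Delta\},\qquad L=\{I_\gamma:\gamma\in M\}.$$
We omit the base point from the notation.

\begin{lemma}\label{L:periods}
\begin{enumerate}
\item Near a point of $Y_B$, write $Y=\{t=\tau(\xi)\}$. The period of the local vanishing cycle is
$$v=(t-\tau(\xi))^{\frac{n-1}2}u(\xi,t),$$
where $u$ is holomorphic and nowhere zero.
\item For real $\xi\in B$, we have $A=\pm v$ in $\Omega$ near $(\xi,a(\xi))$ and near $(\xi,b(\xi))$. The function $A$ extends holomorphically to a neighborhood of $\Omega$, and its germs at points of $U$ belong to $\Phi$.
\item Every $\delta\in\Delta$ over $(\xi,t)\in U$ is obtained from a local vanishing cycle at a point of $Y_\xi$ by transport inside $U_\xi$. In particular, $T_\delta$ is realized by a loop in $U_\xi$, and $I_\delta(\xi,\cdot)\not\equiv0$.
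\item If $\gamma\in M\otimes\C$ and $I_\gamma(\xi,\cdot)\equiv0$ for one $\xi\in B$, then $\langle\gamma,M\rangle=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Near the point of tangency, $x_1,\dots,x_{n-1}$ are coordinates on $X$. The Morse lemma with parameters gives coordinates $y$ in which $x\cdot\xi=\tau(\xi)+y\cdot y$. Let $J(y,\xi)$ be the Jacobian of $(x_1,\dots,x_{n-1})$ with respect to $y$. By the Stokes formula,
$$v=\pm\xi_n^{-1}(t-\tau)^{\frac{n-1}2}\int_{y\in\R^{n-1},\,|y|\le1}J(\sqrt{t-\tau}\,y,\xi)\,dy.$$
The integral is even in $\sqrt{t-\tau}$ and is nonzero at $t=\tau$.

(2) A point of $\partial K$, together with its supporting hyperplane, lies in the conormal variety by continuity. For $\xi\in B$ it is therefore the unique point of tangency, which is nondegenerate and lies in $\Xr$. The nearby sections of $\partial K$ are then the local vanishing spheres, and the Stokes formula gives $A=\pm v$. A connected complex neighborhood of $\Omega$ has connected intersection with $U$, which proves the second assertion.

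(3) By local triviality over $B$, the classes obtained in this way form a locally constant subset of $\Delta$ over $U$. This subset is nonempty, symmetric and invariant under $\pi_1(U)$, so it equals $\Delta$. The last claim follows from (1).

(4) Continue the zero function along a loop in $U_\xi$ realizing $T_\delta$. This gives $\langle\gamma,\delta\rangle I_\delta(\xi,\cdot)\equiv0$ for every $\delta\in\Delta$.
\end{proof}

\section{The root system of the branches}

\begin{lemma}\label{L:finite}
Under the hypotheses of Theorem \ref{T:main}, the set $\Phi$ is finite.
\end{lemma}

\begin{proof}
Consider a small polydisc in $U$ centered at a point of $\Omega$. The group $L$ is countable. For each nonzero $g\in L$, the real $\xi$ with $g(\xi,\cdot)\equiv0$ on the polydisc form a null set. The projections of countably many such polydiscs cover $B\cap\R^n$. Hence there is a real $\xi\in B$ such that $A(\xi,\cdot)$ is algebraic and $g\mapsto g(\xi,\cdot)$ is injective on $L$.

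It follows that the orbit of $A\in\Phi$ under $\pi_1(U_\xi)$ is finite. The image of this group is normal in $\pi_1(U)$, which is transitive on $\Phi$ up to sign. So all its orbits in $\Phi$ are finite. By Lemma \ref{L:periods}(3) there are at most $2|Y_\xi|$ orbits.
\end{proof}

\begin{lemma}\label{L:roots}
Suppose that $\Phi$ is finite.
\begin{enumerate}
\item The polynomial $\prod_{\alpha\in\Phi}(w-\alpha)$ has coefficients in $\C(\xi,t)$. In particular, $A$ is algebraic.
\item If $n$ is odd, the intersection form vanishes on $M$.
\item If $n$ is even, the intersection form descends to a positive definite form on $L$. The set $\Phi$ is a root system in $L\otimes\R$ with root lattice $L$, and all its roots have square $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Periods of algebraic forms in a smooth algebraic family have moderate growth along the boundary of a compactification of the base; see \cite{Ni} and \cite[II.7.9]{D1}. The coefficients are thus single-valued holomorphic functions of moderate growth on $U$, hence rational.

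(2) For $\gamma,\delta\in\Delta$, the periods $I_\gamma-k\langle\gamma,\delta\rangle I_\delta$ of $T_\delta^k\gamma$ belong to $\Phi$ for all $k$. Hence $\langle\gamma,\delta\rangle=0$.

(3) The form descends by Lemma \ref{L:periods}(4). The monodromy acts on $L\otimes\R$ through a finite group which is transitive on $\Phi$. Choose an invariant inner product with $(\alpha,\alpha)=2$ on $\Phi$. For $\alpha\in\Phi$ and $g\in L$, invariance under \eqref{E:PL} gives
$$(g,\alpha)=(g-\langle g,\alpha\rangle\alpha,-\alpha)=-(g,\alpha)+2\langle g,\alpha\rangle.$$
So the two forms coincide. Thus $\Phi$ is a finite spanning set of vectors of square $2$ with integer products, stable under its own reflections.
\end{proof}

In case (3), $\Phi$ is an orthogonal union of systems from the list \eqref{E:list}. We recall that the roots of such a system are exactly the vectors of square $2$ in its root lattice. Also, $L$ is the quotient of $M$ by the radical of the intersection form. Hence $L$ and $\Phi$ can be regarded as local systems on the whole of $R$.

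\section{Irreducibility of the root system}

\subsection{Generation by thimbles}
We use the Lefschetz theorem in the following form \cite[Part II, 1.2]{GM}.

\smallskip
(LT) \emph{Let $S$ be a smooth connected quasi-projective variety of dimension $m$, mapped algebraically to a projective space with finite fibers. If $S_H$ is the preimage of a generic hyperplane, the pair $(S,S_H)$ is $(m-1)$-connected.}
\smallskip

If $S$ is open in the projective space, the isotopy lemma shows that (LT) holds for every hyperplane transversal to a Whitney stratification of the complement.

For $H\in R$ put $V_H=V\cap\nu^{-1}H$. It is a manifold containing $F_H$ as an open subset.

\begin{lemma}\label{L:gen}
Every class in $H_{n-2}(V_H)$ which is homologous to zero in $V$ lies in the image of $M$.
\end{lemma}

\begin{proof}
Let $N_H$ be the quotient of $H_{n-1}(V,V_H)$ by the subgroup generated by all transports of the Lefschetz thimbles at points of $X_0^*$. It suffices to prove that the local system $N$ is zero. Put
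$$R'=R\cup X_0^*,\qquad \mathcal J=\{(x,H)\in V\times R':\nu(x)\in H\}.$$
The set $R'$ is Zariski open in $\Pd$. We study the two projections of the pair $(V\times R',\mathcal J)$.

\emph{Projection to $R'$.} Let $O\subset R'$ be a small ball and $H\in O\cap R$. If $O\subset R$, then $\mathcal J|_O$ retracts to $V_H$. If $O$ is centered on $X_0^*$, it retracts to $V_H$ with a thimble attached. By (LT), the homology of $(V\times O,\mathcal J|_O)$ vanishes below degree $n-1$. In degree $n-1$ it is $H_{n-1}(V,V_H)$ in the first case, and the quotient of this group by the thimble in the second.

Consequently $N$ extends to a local system on $R'$. The sheaves associated with $O\mapsto H^j(V\times O,\mathcal J|_O;N)$ vanish for $j<n-1$, and for $j=n-1$ the quotient maps onto $N$ define a global section. By the Leray spectral sequence this section comes from a class
$$\chi\in H^{n-1}(V\times R',\mathcal J;N).$$
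For each $H\in R$, the class $\chi$ induces the quotient map $H_{n-1}(V,V_H)\to N_H$.

\emph{Projection to $V$.} Fix an algebraic Whitney stratification of $\Pd\setminus R'$ with irreducible strata. None of them has closure $X^*$, so by biduality none of their dual varieties contains $\overline X$. Hence there is a nonempty Zariski open set $V^\circ\subset V$ such that, for $x\in V^\circ$, the hyperplane $\nu(x)^*\subset\Pd$ is transversal to these strata.

Over $V^\circ$ our pair is locally trivial with fiber $(R',R'\cap\nu(x)^*)$, which is $(n-1)$-connected by (LT). Its cohomology with local coefficients therefore vanishes in degrees at most $n-1$, and $\chi$ restricts to zero over $V^\circ$. Thus the composition
\begin{equation}\label{E:comp}
H_{n-1}(V^\circ,V^\circ_H)\longrightarrow H_{n-1}(V,V_H)\longrightarrow N_H
\end{equation}
is zero.

It remains to check that the first arrow is onto for generic $H$. We pass from $V$ to $V^\circ$ in finitely many steps, each removing from an open set $V'$ a closed smooth connected subvariety $S$ of some codimension $c\ge1$. For generic $H$ the Thom isomorphism gives the exact sequence
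$$H_{n-1}(V'\setminus S,V'_H\setminus S)\to H_{n-1}(V',V'_H)\to H_{n-1-2c}(S,S_H).$$
The last group is zero by (LT), because $n-1-2c<\dim S$. So the zero map \eqref{E:comp} is onto, and $N=0$.
\end{proof}

\subsection{Strata of codimension one}

\begin{lemma}\label{L:div}
Let $n$ be even and $\Phi$ finite. Let $S$ be a stratum of dimension $n-2$ such that $S^*$ is a hypersurface. Then the monodromy around a generic point of $S^*$ acts on $L$ by an element of $W(\Phi)$.
\end{lemma}

\begin{proof}
A generic $H_0\in S^*$ is tangent to $\overline{\nu(S)}$ at a single point $p$, and is transversal to all strata away from the finite set $\nu^{-1}(p)$. A normal variety is smooth in codimension one, so we may assume that $\nu^{-1}(p)\subset V$.

Take a pencil $H_s=\{l_0=sl_1\}$, where $l_0,l_1$ are linear forms and $l_1(p)\ne0$. It is transversal to $S^*$ at $H_0$. At each point of $\nu^{-1}(p)$, the function $l_0/l_1$ on $V$ is regular or has an isolated critical point. Outside Milnor balls about these points, the family $V_{H_s}$ is trivial for small $s$. Hence the monodromy on $H_{n-2}(V_{H_s})$ is a product of reflections \eqref{E:PL} in the vanishing spheres $\epsilon$ of morsifications of the critical points \cite{AGV}.

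Each $\epsilon$ has square $2$ and bounds in its Milnor ball. By Lemma \ref{L:gen} it lies in the image of $M$. The inclusion $F_H\subset V_H$ preserves intersection numbers, so this image, modulo its radical, is $L$. Thus $\epsilon$ defines a vector of square $2$ in $L$, which is a root.
\end{proof}

\subsection{Extension from the real hyperplanes}
On the set $\mathcal E=\{(\xi:t)\in\Pd:\xi\cdot\xi\ne0\}$ consider the function
$$\phi=\log\frac{|\xi|^2+|t|^2}{|\xi\cdot\xi|}.$$
With the normalization $\xi\cdot\xi=1$ we have $e^\phi=1+2|\operatorname{Im}\xi|^2+|t|^2$. So $\phi$ is proper and nonnegative, and it vanishes exactly at the real hyperplanes through the origin. It has no other critical points, and its sublevel sets are connected.

\begin{lemma}\label{L:ext}
Let $D'\subset\Pd$ be a finite union of irreducible hypersurfaces whose dual varieties have dimension at most $n-3$. Let $\mathcal L$ be a local system of finite-dimensional complex vector spaces on $\Pd\setminus D'$. Then, for $c>0$, every section of $\mathcal L$ over $\{\phi<c\}\setminus D'$ extends to $\mathcal E\setminus D'$.
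\end{lemma}

\begin{proof}
Let $g$ be a real smooth function near a point $z$, and let $Q$ be its quadratic Taylor term in an affine chart centered at $z$. Call $z$ \emph{bad} for $g$ if either $dg(z)=0$, or there is a complex quadratic form $\sigma$ of rank at most $n-3$ on the hyperplane $T=\ker\partial g(z)$ such that
\begin{equation}\label{E:bad}
Q+\operatorname{Re}\sigma\ge0\quad\text{on }T.
\end{equation}
The restriction $Q|_T$ does not depend on the affine chart.

The second fundamental form of a hypersurface has rank at most the dimension of the dual variety. Hence any local minimum of $g$ on the smooth part of $D'$ is a bad point, with $\sigma$ a multiple of that form. Replacing $y\in T$ by $e^{i\theta}y$ in \eqref{E:bad} shows that $\sigma$ is bounded in terms of $Q$. Therefore being bad is a closed condition on the $2$-jet of $g$.

\emph{No point with $\phi>0$ is bad for $\phi$.} Let $z=(\xi,t)$ with $\xi\cdot\xi=1$ and $\lambda=e^{\phi(z)}>1$. Use the chart $z+z^\perp$, where $z^\perp$ is the Hermitian complement. The space
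$$E=\{(y,0):y\cdot\xi=y\cdot\bar\xi=0\}\subset z^\perp$$
has dimension at least $n-2$ and is stable under conjugation. On it,
$$\phi(\xi+y,t)=\log(\lambda+|y|^2)-\log|1+y\cdot y|.$$
Hence $E\subset T$ and $Q(y)=|y|^2/\lambda-\operatorname{Re}(y\cdot y)$ on $E$.

Suppose that \eqref{E:bad} holds, and put $\beta(y)=y\cdot y-\sigma(y)$. Then $|\beta(y)|\le|y|^2/\lambda$ on $E$. Since the rank of $\sigma$ is less than $\dim E$, the bilinear form of $\sigma|_E$ has a vector $y\ne0$ in its kernel. For this vector,
$$4|y|^2=\beta(y+\bar y)-\beta(y-\bar y)\le\frac{|y+\bar y|^2+|y-\bar y|^2}{\lambda}=\frac{4|y|^2}{\lambda},$$
which is a contradiction.

\emph{Morse theory.} Take a complex Whitney stratification of $\mathcal E$ with open stratum $\mathcal E\setminus D'$, and let $j$ be the inclusion of this stratum. Since $j$ is an affine open embedding, $Rj_*\mathcal L[n]$ is perverse \cite[4.1.3]{BBD}. We use two facts from \cite[Part I, 2.2 and Part II, 6.A]{GM}. Stratified Morse functions are dense among proper smooth functions. If $g$ is one, and $s$ is its value at a critical point of index $k$ on a stratum of complex dimension $e$, then the cohomology of
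$$\big(\{g\le s+\eta\},\{g\le s-\eta\}\big),\qquad\eta>0\text{ small},$$
with coefficients in a perverse sheaf constructible for the stratification is concentrated in degree $k-e$.

For $Rj_*\mathcal L$ this degree becomes $n-e+k$. It is at least $2$, unless $e=n$, or $e=n-1$ and $k=0$. In both exceptional cases the critical point is bad. So sections of $j_*\mathcal L$ extend across any range of levels of $g$ which contains no bad points.

Given $c'>c$, approximate $\phi$ closely by a stratified Morse function with no bad points in the compact set $\{c/4\le\phi\le c'+2\}$. Crossing its levels from about $c/2$ to about $c'+1$, we extend the section to $\{\phi<c'\}\setminus D'$. These sets are connected, so the extensions for different $c'$ agree with each other and with the given section.
\end{proof}

\begin{lemma}\label{L:irr}
If $n$ is even and $\Phi$ is finite, then $\Phi$ is irreducible.
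\end{lemma}

\begin{proof}
Let $\mathcal L$ be the local system on $R$ of complex functions on the set of irreducible components of $\Phi$. Let $D'$ be the union of those $S^*$ which are hypersurfaces and have $\dim S\le n-3$. By biduality, $D'$ satisfies the hypothesis of Lemma \ref{L:ext}. The Weyl group preserves each component of $\Phi$. So by \eqref{E:PL} and Lemma \ref{L:div}, $\mathcal L$ has trivial monodromy around all the other hypersurfaces in $D$, and it extends to $\Pd\setminus D'$.

The origin is interior to $K$, so $S^{n-1}\times\{0\}\subset\Omega$. Hence for small $c$ the function $A$ is holomorphic and even near the set $\{\xi\cdot\xi=1,\ \phi<c\}$. At the points of this set lying in $U$, its germ is a root by Lemma \ref{L:periods}(2). Periods are odd functions, so the two representatives $\pm(\xi,t)$ of a hyperplane give opposite roots. These lie in the same component of $\Phi$.

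The indicator function of that component is a section of $\mathcal L$ over $\{\phi<c\}$ minus a proper algebraic subset. It therefore extends over $\{\phi<c\}\setminus D'$. By Lemma \ref{L:ext} it extends to a Zariski open subset of $\Pd$, and so it is invariant under $\pi_1(R)$. But $\pi_1(R)$ is transitive on $\Phi$. Hence there is only one component.
\end{proof}

\section{Moment conditions and parity}\label{S:parity}

\begin{lemma}\label{L:parity}
If the intersection form takes only even values on $M\times M$, then $K$ is an ellipsoid.
\end{lemma}

\begin{proof}
\emph{Step 1: matching arcs.} By a \emph{matching arc} over $\xi\in B$ we mean a pair $(\Gamma,g)$ of the following kind. The simple piecewise smooth arc $\Gamma\subset\C$ joins two distinct points of $Y_\xi$, is straight near its ends, and otherwise lies in $U_\xi$. The germ $g\in\Phi$ is continued along the interior of $\Gamma$, equals $\pm v$ near both ends, and satisfies
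\begin{equation}\label{E:match}
\int_\Gamma g(\xi,s)s^k\,ds=\mu_k(\xi),\qquad k=0,1,2,\dots
\end{equation}
We claim that every point of $Y_\xi$, for every $\xi\in B$, is an end of a matching arc.

For a real $\xi_0\in B$, take $g=A$ and the segment $[a(\xi_0),b(\xi_0)]$, with small detours around its interior points in $\Sigma_{\xi_0}$. This is a matching arc by \eqref{E:moments} and Lemma \ref{L:periods}(2).

Now move $\xi$ along a path in $B$. Carry $\Gamma$ by an isotopy of $\C$ which follows $\Sigma_\xi$ and is a translation near each of its points, and continue $g$ accordingly. Near the ends $g$ remains equal to $\pm v$. The integral in \eqref{E:match} is locally a holomorphic function of $\xi$. Indeed, the middle part of the arc can be kept fixed, and on the two end pieces the integrand has the form given in Lemma \ref{L:periods}(1). For real $\xi$ near $\xi_0$ the integral equals the polynomial $\mu_k(\xi)$, so \eqref{E:match} persists along the path. As $Y_B$ is connected, the end $(\xi_0,b(\xi_0))$ can be moved to any point of $Y_B$. This proves the claim.

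\emph{Step 2: the ends are determined by $K$.} Fix $\xi\in B$ and put $\rho=\max_K|x|$. The function
$$C_K(t)=\frac1{2\pi i}\int_K\frac{dx}{x\cdot\xi-t}$$
is holomorphic for $|t|>\rho|\xi|$. For a matching arc $(\Gamma,g)$, the function
$$C(t)=\frac1{2\pi i}\int_\Gamma\frac{g(\xi,s)}{s-t}\,ds$$
is holomorphic on $\C\setminus\Gamma$. By \eqref{E:match}, $C=C_K$ for large $|t|$.

By the Plemelj formula, $C$ continues across the interior of $\Gamma$ as $C\pm g$. Therefore the germ of $C_K$ near infinity continues along every path in $U_\xi$, and each continuation has the form $C+I_\gamma(\xi,\cdot)$ with $\gamma\in M$.

Take such a continuation to a point near $\tau\in Y_\xi$, and go once around $\tau$. By \eqref{E:PL} and the hypothesis, $I_\gamma$ changes by an even multiple of $v$. If $\tau$ is an end of $\Gamma$, the loop crosses $\Gamma$ once and $C$ changes by $\pm v$. Otherwise $C$ does not change. Since $v(\xi,\cdot)\not\equiv0$, we conclude that $\tau$ is an end of $\Gamma$ if and only if every continuation of $C_K$ changes by an odd multiple of $v$ around $\tau$.

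This condition does not involve $\Gamma$. So all matching arcs over $\xi$ have the same ends, and Step 1 shows that $Y_\xi$ consists of two points $\tau_1,\tau_2$. Moreover $|\tau_i|\le\rho|\xi|$, because otherwise $C_K$ itself would be holomorphic at $\tau_i$.

\emph{Step 3: the support function.} The functions $\ell=(\tau_1+\tau_2)/2$ and $q=(\tau_1-\tau_2)^2/4$ are holomorphic on $B$ and satisfy $|\ell|\le\rho|\xi|$ and $|q|\le\rho^2|\xi|^2$. By the Riemann extension theorem and Liouville's theorem, $\ell$ is a linear form and $q$ is a quadratic form. For real $\xi\in B$ we have $\{\tau_1,\tau_2\}=\{a(\xi),b(\xi)\}$. By continuity, $q=(b-a)^2/4$ is positive definite and $b=\ell+\sqrt q$ on $\R^n$. This is the support function of an ellipsoid.
\end{proof}

\section{End of the proofs}

\subsection{Proof of Theorem \ref{T:main}}
By Lemmas \ref{L:alg} and \ref{L:finite}, $K$ is semialgebraic and $\Phi$ is finite. By Lemma \ref{L:roots}(1), $A$ is algebraic in $(\xi,t)$. If $n$ is odd, Lemmas \ref{L:roots}(2) and \ref{L:parity} show that $K$ is an ellipsoid.

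Let $n$ be even. By Lemmas \ref{L:roots}(3) and \ref{L:irr}, $\Phi$ is one of the systems \eqref{E:list}. Fix $\xi\in B\cap S^{n-1}$. The form on $L$ is nondegenerate, so by Lemma \ref{L:periods}(4),
\begin{equation}\label{E:inj}
g\mapsto g(\xi,\cdot)\quad\text{is injective on }L\otimes\C.
\end{equation}
The image $G$ of $\pi_1(U_\xi)$ in $\Aut\Phi$ contains $W(\Phi)$ by Lemma \ref{L:periods}(3). The Weyl group of each system \eqref{E:list} is transitive on the roots. Hence the branches of $A(\xi,\cdot)$ are exactly the restrictions of the elements of $\Phi$, and $G$ is the Galois group. This proves (1).

If $\Phi$ has type $A_1$, all intersection numbers on $M$ are even, and $K$ is an ellipsoid by Lemma \ref{L:parity}. Conversely, the section function of an ellipsoid in an even dimension has two branches. \qed

\subsection{Proof of Theorem \ref{T:examples}}
After dilation by $\varepsilon^{-1/2}$, the component $K$ tends smoothly to the unit ball as $\varepsilon\to0$. So for small $\varepsilon$ it is convex, with analytic boundary of positive curvature. A polynomial has finitely many critical values, so we may also assume that the complex hypersurface $X=\{x\cdot x+f=\varepsilon\}$ is nonsingular.

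The polynomial $f$ depends on $x_1,\dots,x_k$, where $k$ is $1$ or $2$. It is quasihomogeneous of degree $1$, with positive weights less than $1/2$. Give the other variables weight $1/2$. Then $X$ has the equation
$$f+x_{k+1}^2+\dots+x_n^2+(\text{terms of lower weight})=0.$$
After a complex orthogonal change of $x_{k+1},\dots,x_n$, a generic hyperplane has the form $x_n=l(x_1,\dots,x_k)$ with $l$ affine. So $F_H$ has the equation
$$f+x_{k+1}^2+\dots+x_{n-1}^2+(\text{terms of lower weight})=0.$$

A nonsingular hypersurface of this form is diffeomorphic to the Milnor fiber of its leading part. Indeed, a weighted dilation makes the lower terms arbitrarily small, and the hypersurface is then transversal to all weighted spheres of radius at least $1$. Hence $X$ is homotopy equivalent to a bouquet of $(n-1)$-spheres. In particular it is irreducible, and so it is the Zariski closure of $\partial K$. Likewise, $H_{n-2}(F_H)$ is the Milnor lattice of a simple singularity in an odd number of variables. With the form $\langle\ ,\ \rangle$, this is the root lattice of the system $\Psi$ named in the table \cite{AGV}.

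All strata other than $X$ lie over the hyperplane at infinity, and tangency to them does not depend on $t$. So $\Sigma_\xi=Y_\xi$ for $\xi\in B$. The function $x\cdot\xi$ then presents $X$, up to homotopy, as $F_H$ with thimbles attached. Since $H_{n-2}(X)=0$, the set $\Delta$ generates $H_{n-2}(F_H)$.

The set $\Delta$ consists of vectors of square $2$ and is stable under its own reflections. It is thus a root system with the same root lattice as $\Psi$, and so $\Delta=\Psi$. By Lemma \ref{L:periods}(4) the period map is injective, whence $\Phi\cong\Psi$. By Lemma \ref{L:roots}(1), $A$ is algebraic. Finally, $\pi_1(U_\xi)$ is generated by loops around the points of $Y_\xi$, which act by reflections. Hence $G=W(\Phi)$.

For $n=2$ the same argument realizes $A_r$ for $r\ge2$, and the disc has type $A_1$. For any planar body, $F_H$ is a finite set, and $H_0(F_H)$ is a root lattice of type $A$. All irreducible subsystems of a system of type $A$ are again of type $A$. \qed

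\subsection{Proofs of the corollaries}
The numbers in Corollary \ref{C:degree} are the numbers of roots in the systems \eqref{E:list}. The degrees $2,6,12,24$ belong only to $A_1,A_2,A_3,D_4$, and for these types $\Aut\Phi$ is solvable. For all other types $W(\Phi)$ contains the symmetric group $S_5$. This proves Corollary \ref{C:degree}.

Suppose that $K$ satisfies the hypothesis of Corollary \ref{C:three} and is not an ellipsoid. By Theorem \ref{T:main}, $n$ is even and $\Phi$ is irreducible of rank at least $2$. So it contains roots $\alpha$, $\beta$ and $\alpha+\beta$. Choose $\xi\in B$ for which the three-term equation holds. By \eqref{E:inj}, $z=\alpha/\beta$ is a nonconstant function of $t$.

After division by a power of $A$, the exponents of the equation are $0<k<m$. All branches satisfy it, so the vectors $(1,w^k,w^m)$ for $w=\beta,\alpha,\alpha+\beta$ are linearly dependent. This means that
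$$(z^k-1)\big((1+z)^m-1\big)-(z^m-1)\big((1+z)^k-1\big)=0.$$
The left side is a nonzero polynomial in $z$, since its linear coefficient is $k-m$. Hence $z$ is constant, a contradiction.

On the other hand, a body of type $A_2$ exists in every even dimension and is not an ellipsoid. Its branches are $\pm\alpha,\pm\beta,\pm(\alpha+\beta)$, so
$$A^6-2pA^4+p^2A^2-q=0,\qquad p=\alpha^2+\alpha\beta+\beta^2,\quad q=\alpha^2\beta^2(\alpha+\beta)^2.$$
By Lemma \ref{L:roots}(1), $p$ and $q$ are rational in $(\xi,t)$. Clearing denominators gives a four-term equation with polynomial coefficients. \qed

\section{Concluding remarks}
\begin{itemize}
\item Neither smoothness nor convexity can be omitted from Corollary \ref{C:three}. For a triangle in $\R^2$ and for a spherical shell in $\R^3$, the function $A_K(\xi,\cdot)$ is given piecewise by at most two polynomials, and so satisfies a quadratic equation.
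\item The Galois group is determined by Theorem \ref{T:main} only up to symmetries of the Dynkin diagram. It equals $W(\Phi)$ for the types $A_1$, $E_7$, $E_8$, which have none. By the argument in the proof of Theorem \ref{T:examples}, it also equals $W(\Phi)$ whenever $X\subset\C^n$ is nonsingular. We do not know whether a smooth convex body can have a larger Galois group.
\item The classification concerns the types of section functions. Apart from type $A_1$, we have not described all the bodies of a given type.
\end{itemize}

\end{document}
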